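\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lem}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\ho}{\mathrm{hom}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Aff}{Aff}
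\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Griff}{Griff}

\begin{document}

\title[Griffiths groups of tropical abelian varieties]
{Symbols of affine functions and Griffiths groups of very general tropical abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the rational Griffiths groups of a very general principally
polarized tropical abelian variety, in every dimension $g$ and for cycles of
every dimension. Their summands are indexed by the ways of writing $g+2$ as a
sum of two or more consecutive integers greater than $1$, and we give the
dimension of each. As an application, we list all $g$ for which homological
and algebraic equivalence agree up to torsion. The list begins with
$1,2,4,6,8,14,26,30$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

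Let $Q=(Q_{ij})$ be a positive definite real symmetric matrix of size
$g\geq1$. Let $X=\bR^g/Q\bZ^g$ be the corresponding principally polarized
tropical abelian variety, whose integral tangent vectors are the elements of
$\bZ^g$. For $0\leq d\leq g$, we have the $\bQ$-vector spaces
\[Z_d(X)_\alg\subset Z_d(X)_\ho\subset Z_d(X)\]
of algebraically trivial, homologically trivial, and arbitrary tropical
$d$-cycles with rational weights. The quotient
$\Griff_d(X)\coloneqq Z_d(X)_\ho/Z_d(X)_\alg$ is the (rational)
\emph{tropical Griffiths group}. We say that $X$ is \emph{very general} if the
numbers $Q_{ij}$ with $i\leq j$ are linearly independent over $\bQ$.

Call a pair of integers $(u,v)$ \emph{admissible} if
\begin{equation}\label{eq:admissible}
2\leq u<v,\qquad g+2=u+(u+1)+\cdots+v.
\end{equation}
To such a pair we attach the integer $s(u,v)=\frac12(v-u)(u+v-3)$ and the set
of $g$ integers
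\[T(u,v)=\{-(v-1),\dots,-u\}\cup\{1,\dots,u-2\}\cup\{v,\dots,g+1\}.\]

\begin{theorem}\label{th:1}
Suppose that $X$ is very general. Then for every $d$, there is a decomposition
\[\Griff_d(X)=\bigoplus_{\substack{(u,v)\text{ admissible}\\ v-u\leq d\leq v-2}}\Griff_d(X)_{u,v}\]
with the following properties:
\begin{enumerate}[(i)]
  \item the summand $\Griff_d(X)_{u,v}$ is nonzero, of dimension
      \[\frac{1}{1!\,2!\cdots(g-1)!}\prod_{\substack{x,y\in T(u,v)\\ x<y}}(y-x);\]
  \item for every integer $n\geq1$, the pushforward $[n]_*$ along
      multiplication by $n$ acts on it by $n^{2d+s(u,v)}$.
\end{enumerate}
\end{theorem}

We prove this theorem and its corollary in Section \ref{ss:triviality}.

\begin{corollary}\label{co:1}
Suppose that $X$ is very general. Then
\begin{enumerate}
  \item $\Griff_d(X)=0$ for all $d$ if and only if $g+2$ is a power of $2$,
      or $g+2=2^e\ell$ where $\ell=2^{e+1}\pm1$ is a prime;
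  \item $\Griff_1(X)\neq0$ if and only if $g$ is odd and $g\geq3$;
  \item $\Griff_d(X)=0$ if $d\geq g/2$.
\end{enumerate}
\end{corollary}

The dimensions in (1) are $g=1,2,4,6,8,14,26,30,62,126,134,\dots$; the minus
sign corresponds to $g+2$ being an even perfect number. For $g\leq8$, the
nonzero groups are as follows.
\[\begin{array}{c|c|ccc}
g & g+2 & \dim\Griff_1 & \dim\Griff_2 & \dim\Griff_3\\ \hline
3 & 2+3 & 15 & 0 & 0\\
5 & 3+4 & 840 & 840 & 0\\
7 & 4+5=2+3+4 & 51975 & 71379 & 51975
\end{array}\]
The first even dimension with a nonzero group is $g=10$, where $d=2,3$.

\medskip

In \cite{Zha15}, Zharkov proves a tropical version of Ceresa's theorem
\cite{Cer83}: a generic tropical curve of type $K_4$ is not algebraically
equivalent to its negative in its Jacobian. Algebraic equivalence on tropical
tori is developed further by Gross and Shokrieh \cite{GS23}, whose definition
we use, and by Corradini \cite{Cor26}. Amini, Corey and Monin \cite{ACM25}
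construct tropical Abel--Jacobi maps and derive from them an obstruction to
algebraic triviality for cycles of any dimension. The examples in
\cite{Zha15,ACM25} live on Jacobians, and a very general $X$ is not a Jacobian
once $g\geq4$. We know of no published determination of whether the Griffiths
groups of such $X$ vanish.

Over the complex numbers, the corresponding question is a classical one. Nori
\cite{Nor89} shows that the Griffiths group of a very general abelian
threefold has infinite rank, and Fakhruddin \cite{Fak96} shows the same for
cycles of dimensions $1$ and $2$ on a very general abelian fivefold. These are
exactly the pairs $(g,d)$ with $g\leq6$ in the above table. Their cycles come
from Jacobians and Prym varieties, and as far as we know, the question is open
for every $g\geq6$. Theorem \ref{th:1} answers its tropical form for all $g$.

\begin{remark}
We make two comments on the scope of Theorem \ref{th:1}.
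\begin{enumerate}
  \item The obstruction of \cite{ACM25} takes values in a quotient of
      $H_{d+2,d-1}(X,\bR)$, on which $[n]_*$ acts by $n^{2d+1}$. As
      $s(u,v)\geq2$ for $g\neq3$, an invariant of this weight detects none of
      our groups except the one in dimension $3$.

  \item We do \emph{not} settle the complex question. In particular, we do
      not know whether the cycles found here for $g\geq7$ lift to algebraic
      cycles, even up to algebraic equivalence.
\end{enumerate}
\end{remark}

The exceptional dimensions in Corollary \ref{co:1} disappear, apart from
$g=1$, when we pass to the square.

\begin{theorem}\label{th:2}
If $X$ is very general of dimension $g\geq2$, then $\Griff_1(X\times X)\neq0$.
\end{theorem}

Our main tool is a cycle class that records the symbol
$\ell_1\wedge\cdots\wedge\ell_p$ of the affine equations of each cell,
\emph{constant terms included}. Representing a cycle by the symbol of its local
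equations goes back to Bloch \cite{Blo74}, and is how Liu \cite{Liu17} defines
tropical cycle classes on Berkovich spaces. We compare polyhedral chains with
bar complexes as in the theory of translational scissors congruence
\cite{Dup01,Mor93}, by a general position argument of the kind used in
\cite{NS89}. Detecting algebraic equivalence by passing to indecomposable
classes is modeled on the infinitesimal invariant of Voisin \cite{Voi14}. The
resulting complex is computed by Kostant's theorem, as it is for homogeneous
variations of Hodge structure \cite{Zuc81}.

Section \ref{ss:review} recalls tropical cycles and their equivalence
relations. In Section \ref{ss:symbol}, we define the cycle class and prove a
moving lemma. In Section \ref{ss:kostant}, we determine the indecomposable
classes when $X$ is very general. In Section \ref{ss:triviality}, we identify
them with the Griffiths group and deduce the results stated above.

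\subsection*{Conventions and Notation}

\begin{itemize}
  \item Tensor products and exterior powers are taken over $\bQ$, except for
      exterior powers of lattices. In particular, $\ext\bR$ is the exterior
      algebra of the $\bQ$-vector space $\bR$, in which real numbers have
      degree $1$.

  \item For $V=\bR^n$, we put $N=\bZ^n$ and $M=\mathrm{Hom}(N,\bQ)$. A
      \emph{flat} of $V$ is a translate of a real subspace spanned by elements
      of $N$. A \emph{cell} is a compact convex polytope all of whose faces
      span flats. For a cell $\sigma$, we denote by $N_\sigma\subset N$ the
      lattice of vectors parallel to $\sigma$.

  \item A \emph{tropical torus} is the quotient of $V$ by a discrete subgroup
      of rank $n$. When we discuss $d$-cycles on a tropical torus $X$, we put
      $p=\dim X-d$.

  \item A \emph{tropical curve} is a compact connected metric graph without
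      leaves, with its smooth tropical structure: the integral affine
      functions are the harmonic functions with integral slopes.
\end{itemize}

\section{Review of tropical cycles}
\label{ss:review}

In this section, we set up polyhedral chains and recall the definitions we need
from \cite{MZ14,GS23}. Let $\Lambda\subset V=\bR^n$ be a discrete subgroup of
any rank, and put $Y=V/\Lambda$.

Denote by $C_k(V)$ the $\bQ$-span of the currents of integration over oriented
cells of dimension $k$. We have $C_k(V)=\bigoplus_{\dim L=k}P(L)$, where $L$
runs over flats and $P(L)$ is spanned by the $k$-dimensional cells in $L$. A
\emph{coefficient system} $\cF$ is a contravariant functor from the set of
flats, ordered by inclusion, to $\bQ$-vector spaces. It gives a complex with
terms
\[C_k(V,\cF)=\bigoplus_{\dim L=k}P(L)\otimes\cF(L),\]
which is an exact functor of $\cF$. If $\cF$ is $\Lambda$-equivariant, then we
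denote by $C_\bullet(Y,\cF)$ the complex of $\Lambda$-coinvariants, and by
$H_k(Y,\cF)$ its homology. We regard a $\bQ[\Lambda]$-module as a constant
equivariant system.

\begin{lem}\label{le:flat}
We have that
\begin{enumerate}
  \item the chains supported in a given flat form a resolution of $\bQ$;
  \item $C_k(V,\cF)$ is a flat $\bQ[\Lambda]$-module for every equivariant
      $\cF$.
\end{enumerate}
In particular, $H_k(Y,K)=H_k(\Lambda,K)$ for every $\bQ[\Lambda]$-module $K$.
\end{lem}

\begin{proof}
Finitely many cells in a flat are unions of cells of a single subdivision of a
large cell by hyperplanes. The augmented cellular complex of this subdivision
is exact, which gives (1).

For (2), let $\Lambda_L$ be the stabilizer of $L$. Finitely many
$\Lambda_L$-orbits of cells of full dimension in $L$ form a locally finite
family. Modulo null sets, the Boolean ring generated by this family has bounded
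atoms, which are finite unions of cells, and each member of the family is a
finite union of atoms. The group $\Lambda_L$ permutes the atoms freely. Thus
$P(L)$, and hence $P(L)\otimes\cF(L)$, is a filtered union of free
$\bQ[\Lambda_L]$-modules. Finally, $C_k(V,\cF)$ is a direct sum of modules
induced from these.
\end{proof}

A \emph{tropical $d$-cycle} on $Y$ (with compact support) is a finite rational
combination $Z=\sum w_\sigma\sigma$ of $d$-dimensional cells, modulo $\Lambda$
and subdivision, that is balanced. This means that after subdividing locally
into a polyhedral complex, we have
\[\sum_{\sigma\supset\tau}w_\sigma n_{\sigma/\tau}=0\quad\text{in }(N/N_\tau)_\bQ\]
for every $(d-1)$-dimensional cell $\tau$, where $n_{\sigma/\tau}$ is the
generator of $N_\sigma/N_\tau$ pointing into $\sigma$. An orientation of
$\sigma$ determines a generator $e_\sigma$ of $\ext^dN_\sigma$. The balancing
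condition says precisely that
\begin{equation}\label{eq:hom}
\sum w_\sigma\,\sigma\otimes e_\sigma\in C_d(Y,\ext^dN_\bQ)
\end{equation}
is closed. We say that $Z$ is \emph{homologically trivial} if \eqref{eq:hom} is
a boundary.

Now let $X$ be a tropical torus, $B$ a tropical curve, and $W$ a tropical
$(d+1)$-cycle on $B\times X$. For $b\in B$, the \emph{fiber} $W_b\in Z_d(X)$ is
the intersection product of $W$ with the pullback of the divisor $b$. To make
it explicit, choose a half-edge at $b$, with length coordinate $t$. The divisor
$b$ is locally defined by the function equal to the distance from $b$ on this
half-edge and to zero on the others. So the weight in $W_b$ of a cell
$\tau\subset\{b\}\times X$ is
\begin{equation}\label{eq:fiber}
\sum_\sigma w_\sigma\,[\bZ:t(N_\sigma)],
\end{equation}
where $\sigma$ runs over the cells of $W$ that have $\tau$ as a facet and
extend over the chosen half-edge.

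\begin{definition}[{\cite{Zha15}, \cite[\S5]{GS23}}]
The space $Z_d(X)_\alg$ of \emph{algebraically trivial} cycles is spanned by
the differences $W_b-W_{b'}$, for all $B$, $W$ and $b,b'\in B$.
\end{definition}

The next lemma is \cite[Proposition 5.4]{GS23} in the case of Jacobians.

\begin{lem}\label{le:translate}
Let $X=\bR^g/Q\bZ^g$ with $Q$ symmetric and positive definite. Then every
tropical cycle $Z$ on $X$ is algebraically equivalent to each of its translates
$T_xZ$.
\end{lem}

\begin{proof}
The domains of linearity of the tropical theta function
$\max_{m\in\bZ^g}(m\cdot x-\frac12m\cdot Qm)$ of \cite{MZ08} form a periodic
decomposition of $\bR^g$ into cells. Give each edge of it the normalized volume
of the dual $(g-1)$-dimensional lattice polytope as weight. The edges are then
balanced at each vertex, by Minkowski's relation among the facets of the dual
$g$-dimensional polytope. Let $B$ be the quotient of the $1$-skeleton by
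$Q\bZ^g$, in which the length of an edge is its lattice length divided by its
weight. Then the inclusion $f\colon B\to X$ is a tropical morphism.

The image of $B\times Z$ under the automorphism $(b,x)\mapsto(b,x+f(b))$ has
fibers $T_{f(b)}Z$. Thus the subgroup of $\bR^g$ acting trivially on
$Z_d(X)/Z_d(X)_\alg$ contains a segment parallel to each edge. The edges span
$\bR^g$, so this subgroup is $\bR^g$.
\end{proof}

\section{Cycle classes with values in symbols}
\label{ss:symbol}

In this section, we refine the homology class \eqref{eq:hom} and show that
every refined class comes from a cycle. We keep the notation $Y=V/\Lambda$,
with $\dim V=n$.

Let $\Aff=M\oplus\bR$ be the $\bQ$-vector space of affine functions on $V$ with
rational slope. An element $x\in V$ acts on it by
$(T_x\ell)(z)=\ell(z-x)$. Put $K^p=\ext^p\Aff$, or $K^p_Y$ if we need to name
the space. For a flat $L$, let $I(L)\subset\Aff$ be the subspace of functions
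vanishing on $L$. Then $\ext^pI$ is an equivariant subsystem of the constant
system $K^p$. By Lemma \ref{le:flat} (2), we have an exact sequence
\begin{equation}\label{eq:adapted}
0\to C_\bullet(Y,\ext^pI)\to C_\bullet(Y,K^p)\to C_\bullet(Y,K^p/\ext^pI)\to0.
\end{equation}
We call chains in the first complex \emph{adapted}.

Let $d+p=n$. We identify $\ext^dN_\bQ$ with $\ext^pM$ by
$e\mapsto\det(e\wedge\cdot)$. For an oriented $d$-dimensional cell $\sigma$
spanning $L$, let $\ell_\sigma$ be the element of the line $\ext^pI(L)$ whose
slope is $e_\sigma$. The assignment
\[\sum w_\sigma\sigma\mapsto\sum w_\sigma\,\sigma\otimes\ell_\sigma\]
identifies rational combinations of $d$-dimensional cells with adapted chains
of degree $d$. Since the slope map $\ext^pI(L)\to\ext^pM$ is injective for
\emph{every} flat $L$, the boundary of this chain vanishes along a cell if and
only if that of \eqref{eq:hom} does. Therefore, tropical $d$-cycles are the
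same as closed adapted chains of degree $d$, and we will not distinguish them.

\begin{definition}[Symbol class]
We denote by $\cl\colon Z_d(Y)\to H_d(Y,K^p)$ the map sending a closed adapted
chain to its homology class.
\end{definition}

\begin{proposition}\label{pr:moving}
Let $d+p=n$. If $c\in C_d(Y,K^p)$ has adapted boundary, then $c$ differs from
an adapted chain by a boundary. In particular, $\cl$ is surjective.
\end{proposition}

\begin{proof}
By Lemma \ref{le:flat} (2) and Lemma \ref{le:moving} below,
$C_\bullet(V,K^p/\ext^pI)$ is a complex of flat $\bQ[\Lambda]$-modules in
nonnegative degrees that is exact in degrees at most $d$. So its coinvariants
are exact in these degrees as well. Now use \eqref{eq:adapted}.
\end{proof}

\begin{lem}\label{le:moving}
We have $H_k(V,K^p/\ext^pI)=0$ whenever $k+p\leq n$.
\end{lem}

\begin{proof}
We treat all $p$ at once.

\textbf{Step 1.} For a $\bQ$-vector space $U$, let $\mathrm{B}_\bullet(U)$ be
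the bar complex of its additive group with rational coefficients, so that
$\mathrm{B}_r(U)$ has basis $U^r$. The map
$[u_1|\cdots|u_r]\mapsto u_1\wedge\cdots\wedge u_r$ kills boundaries. The
Pontryagin product gives an isomorphism $\ext^rU\to H_r(U,\bQ)$
\cite[Theorem V.6.4]{Bro82}, and its composition with our map is $r!$. So we
have a quasi-isomorphism $\mathrm{B}_\bullet(U)\to\bigoplus_p\ext^pU[p]$,
functorial in $U$. It follows that the total complex of
$C_\bullet(V,\mathrm{B}_\bullet(I))$ is quasi-isomorphic to
$\bigoplus_pC_\bullet(V,\ext^pI)[p]$.

On the other hand, $C_\bullet(V,\mathrm{B}_r(I))$ is the direct sum, over
$(\ell_1,\dots,\ell_r)\in\Aff^r$, of the complexes of chains supported in
$\{\ell_1=\cdots=\ell_r=0\}$. This set is empty or a flat. By Lemma
\ref{le:flat} (1), the same total complex is quasi-isomorphic to the subcomplex
$\mathrm{B}'_\bullet\subset\mathrm{B}_\bullet(\Aff)$ spanned by tuples with a
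common zero. Both quasi-isomorphisms are compatible with those obtained by
putting the constant system $\Aff$ in place of $I$. Taking quotients, we get
\begin{equation}\label{eq:bar}
H_r(\mathrm{B}_\bullet(\Aff)/\mathrm{B}'_\bullet)\simeq\bigoplus_{k+p=r}H_k(V,K^p/\ext^pI).
\end{equation}

\textbf{Step 2.} Let $E_\bullet$ be the homogeneous bar resolution of $\Aff$,
with $E_r$ having basis $\Aff^{r+1}$. Let $E'_\bullet$ be the subcomplex
spanned by the tuples $(\ell_0,\dots,\ell_r)$ that take a common value at some
point of $V$. Then $E_\bullet/E'_\bullet$ is a complex of free
$\bQ[\Aff]$-modules with coinvariants
$\mathrm{B}_\bullet(\Aff)/\mathrm{B}'_\bullet$. To show that \eqref{eq:bar}
vanishes for $r\leq n$, it thus suffices to show that the reduced homology of
$E'_\bullet$ vanishes in degrees less than $n$.

Take a reduced cycle $z\in E'_r$ with $r<n$. For each of the finitely many
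tuples occurring in $z$, the set $\{\ell_0=\cdots=\ell_r\}$ is a flat of
positive dimension. As $M$ is not a finite union of proper affine subspaces,
there is $\ell\in\Aff$ such that, for each of these tuples, $\ell-\ell_0$ is
not constant on this flat. Then $\ell-\ell_0$ has a zero on it, that is,
$(\ell,\ell_0,\dots,\ell_r)\in E'_{r+1}$. So the cone over $z$ with vertex
$\ell$ lies in $E'_\bullet$, and its boundary is $z$.
\end{proof}

\section{Indecomposable classes}
\label{ss:kostant}

In this section, we compute the target of the symbol class. Let
$X=\bR^g/\Lambda$ be a tropical torus, for the moment arbitrary, where
$\Lambda$ is spanned by the columns $\lambda_1,\dots,\lambda_g$ of a matrix
$Q$. Put
\[\cH^{p,q}=H_{g-p}(X,K^q).\]
Constant functions are invariant under $\Lambda$, so every $r\in\bR$ gives a
map $r\wedge\colon\cH^{p,q}\to\cH^{p,q+1}$.

\begin{definition}
We denote by $\cD^p\subset\cH^{p,p}$ the span of the classes $r\wedge w$ with
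$r\in\bR$ and $w\in\cH^{p,p-1}$, and call its elements \emph{decomposable}.
\end{definition}

Let $m_1,\dots,m_g\in M$ be the coordinate functions, and let
$y_1,\dots,y_g$ be the basis of $\Lambda_\bQ^*$ dual to
$\lambda_1,\dots,\lambda_g$. Put $H=\Lambda_\bQ^*\oplus M$ and
$\cA=\ext(\bR\oplus H)$. This algebra has three gradings: the \emph{real
degree}, the \emph{$y$-degree} and the \emph{$m$-degree}. Let $\iota_i$ be the
odd derivation of $\cA$ sending $m_i$ to the unit and killing $\bR$,
$\Lambda^*_\bQ$ and the other $m_j$. For $x\in\bR^g$, put
$D_x=\sum_im_i(x)\wedge\iota_i$. It is nilpotent on $K^q$, where we have
$T_x=\exp(-D_x)$.

\begin{lem}\label{le:koszul}
The space $\cH^{p,q}$ is the part of the cohomology of $\cA$, for the
differential
\[\delta=\sum_jy_j\wedge D_{\lambda_j}=-\sum_{i,j}Q_{ij}\wedge y_j\wedge\iota_i,\]
in which the $y$-degree is $p$ and the other two degrees add up to $q$. This
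identification respects $r\wedge$ up to sign. Moreover, for $Z\in Z_d(X)$ we
have that
\begin{enumerate}
  \item $Z$ is homologically trivial if and only if $\cl(Z)$ lies in the part
      $\cH^{p,p}_+$ of positive real degree;
  \item $\cl(T_xZ)=\exp(-D_x)\cl(Z)$;
  \item for $n\geq1$, the class $\cl([n]_*Z)$ is obtained from $\cl(Z)$ by
      multiplying its component of real degree $s$ by $n^{2d+s}$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{le:flat}, we have
$H_d(X,K^q)=\mathrm{Tor}_d^{\bQ[\Lambda]}(\bQ,K^q)$. Since $K^q$ is killed by a
power of the augmentation ideal, we may replace $\bQ[\Lambda]$ by its
completion. The exponential identifies the latter with the completion of
$\mathrm{Sym}\,\Lambda_\bQ$. So $H_d(X,K^q)$ is the homology of the Koszul
complex $\ext^\bullet\Lambda_\bQ\otimes K^q$ of the operators $-D_{\lambda_j}$,
functorially in the pair $(\Lambda,K^q)$. The isomorphism
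$\ext^d\Lambda_\bQ\simeq\ext^p\Lambda_\bQ^*$ turns its differential into
$\pm\delta$.

The class of \eqref{eq:hom} is the image of $\cl(Z)$ under the slope map
$K^p\to\ext^pM$. This is the component of real degree $0$, where there are no
coboundaries; so (1) holds. Translation induces the identity on the homology of
the resolution $C_\bullet(V)$, so it acts through the coefficients; this gives
(2). For (3), put $\phi(\ell)(x)=n\ell(x/n)$ for $\ell\in\Aff$. Then
$[n]_*(\sigma\otimes\ell_\sigma)=n^d\cdot(n\sigma)\otimes\phi(\ell_\sigma)$.
Thus $[n]_*$ is $n^d$ times the map induced by the endomorphism $(n,\phi)$ of
$(\Lambda,K^p)$. The latter is multiplication by $n$ on $\Lambda$ and on $\bR$,
and the identity on $M$.
\end{proof}

From now on in this section, $Q$ is symmetric and positive definite, and $X$ is
very general. Let $\Gamma\subset\bR$ be the $\bQ$-span of the $Q_{ij}$, and
choose a complement $\Gamma'$. Then
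$\cA=\ext\Gamma'\otimes\cA_\Gamma$ as complexes, where
$\cA_\Gamma=\ext\Gamma\otimes\ext H$.

Put $\theta=\sum_im_i\wedge y_i$. Its stabilizer in $\mathfrak{gl}(H)$ is
$\mathfrak{sp}_{2g}$; we give $y_i$ the weight $\epsilon_i$ and $m_i$ the
weight $-\epsilon_i$. The operators $y_j\wedge\iota_i+y_i\wedge\iota_j$ for
$i<j$ and $y_i\wedge\iota_i$ form a basis of the abelian nilradical $\fn$ of
the Siegel parabolic subalgebra. Because the $Q_{ij}$ with $i\leq j$ are
linearly independent, we may identify them with the dual basis of $\fn^*$. Then
$(\cA_\Gamma,-\delta)$ is the Chevalley--Eilenberg complex of $\fn$ with
coefficients in $\ext H$, and
\begin{equation}\label{eq:lie}
\bigoplus_{p,q}\cH^{p,q}=\ext\Gamma'\otimes H^\bullet(\fn,\ext H).
\end{equation}
The Levi subgroup $\GL_g(\bQ)$ acts on the differential algebra $\cA_\Gamma$
and preserves the three gradings. We also have the Lefschetz decomposition
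\begin{equation}\label{eq:lefschetz}
\ext H=\bigoplus_{k=0}^g\bigoplus_{i=0}^{g-k}\theta^i\wedge P_k,
\end{equation}
where $P_k\subset\ext^kH$ is the irreducible $\mathfrak{sp}_{2g}$-module of
highest weight $\omega_k=\epsilon_1+\cdots+\epsilon_k$.

We recall Kostant's theorem in this case. Put $\rho=(g,\dots,1)$. For
$S\subset\{1,\dots,g\}$, change the signs of the entries of $\rho$ that belong
to $S$ and sort the result decreasingly. Call this sequence $\rho_S$, and let
$w_S$ be the signed permutation with $w_S\rho=\rho_S$. The set
\[\Phi_S=\{(i,j)\mid i\leq j,\ (\rho_S)_i+(\rho_S)_j<0\}\]
has $\|S\|\coloneqq\sum_{b\in S}b$ elements.

\begin{theorem}[{\cite[Theorem 5.14]{Kos61}}]\label{th:kostant}
Let $U_\mu$ be the irreducible $\mathfrak{sp}_{2g}$-module of highest weight
$\mu$. Then $H^\bullet(\fn,U_\mu)=\bigoplus_SF_{\mu,S}$, where $F_{\mu,S}$ lies
in degree $\|S\|$ and is the irreducible $\GL_g$-module of highest weight
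$w_S(\mu+\rho)-\rho$. It is generated by the class of
\[\eta_S=\Big(\bigwedge_{(i,j)\in\Phi_S}Q_{ij}\Big)\otimes x_S,\]
where $x_S$ spans the weight space of $U_\mu$ of weight $w_S\mu$.
\end{theorem}

All objects here are split over $\bQ$, so the theorem holds over $\bQ$.

\begin{lem}\label{le:generator}
Let $0\leq k\leq g$ and put $a=g-k$. For $0\leq j\leq k$, put
$S_j=\{a+1,\dots,a+j\}$. Then
\[H^\bullet(\fn,P_k)\big/\,\Gamma\wedge H^\bullet(\fn,P_k)\simeq\bigoplus_{j=0}^kF_{\omega_k,S_j}.\]
The $j$-th summand has $m$-degree $j$, $y$-degree $k-j$, and real degree
$ja+j(j+1)/2$.
\end{lem}

\begin{proof}
The weight $w_S\omega_k$ is obtained from $\rho_S$ by replacing the entries of
absolute value greater than $a$ by their signs, and the others by $0$. So
$F_{\omega_k,S}$ has $m$-degree $j=\#\{b\in S\mid b>a\}$ and $y$-degree $k-j$.
Among the sets with a given $j$, the set $S_j$ has the smallest $\|S\|$.
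Multiplication by $\Gamma$ preserves the $m$-degree and raises the real degree.
Hence $\Gamma\wedge H^\bullet(\fn,P_k)$ has no component in the tridegree of
$F_{\omega_k,S_j}$.

Suppose that $S$ is none of the $S_j$. Then there is $b\in S$ with $b\neq a+1$
and $b-1\notin S$. Define $S'$ by replacing $b$ with $b-1$, or by removing $b$
if $b=1$. To pass from $\rho_S$ to $\rho_{S'}$, we replace the entries $b-1$
and $-b$ by $b$ and $-(b-1)$ in the same positions; if $b=1$, we replace $-1$
by $1$. So $\Phi_S$ is the union of $\Phi_{S'}$ and one more pair $(i,i')$.
Since $b\neq a+1$, we also have $w_S\omega_k=w_{S'}\omega_k$. Therefore
$\eta_S$ is a nonzero multiple of $Q_{ii'}\wedge\eta_{S'}$. As
$\Gamma\wedge H^\bullet(\fn,P_k)$ is stable under $\GL_g(\bQ)$, it contains
$F_{\omega_k,S}$.
\end{proof}

\begin{proposition}\label{pr:indecomposable}
The quotient $\cH^{p,p}_+/\cD^p$ is a direct sum indexed by the admissible
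pairs $(u,v)$ with $v-u\leq d\leq v-2$. The summand of $(u,v)$ has real degree
$s(u,v)$, and its dimension is the number in Theorem \ref{th:1} (i).
\end{proposition}

\begin{proof}
By \eqref{eq:lie}, \eqref{eq:lefschetz} and Lemma \ref{le:generator}, the
quotient of $\bigoplus\cH^{p,q}$ by the multiples of $\bR$ is the direct sum of
the spaces $\theta^i\wedge F_{\omega_k,S_j}$ with $0\leq i\leq a=g-k$ and
$0\leq j\leq k$. Such a space has real degree $s=ja+j(j+1)/2$, which is
positive if and only if $j\geq1$. It lies in bidegree $(p,p)$ if and only if
\[p=i+k-j=i+j+s.\]
The second equality says that $k=s+2j$, or equivalently,
\[g+2=(j+1)(a+2)+\frac{j(j+1)}{2}.\]
This is \eqref{eq:admissible} for $u=a+2$ and $v=a+j+2$, and it implies
$j\leq k$. We then have $s=s(u,v)$. The first equality says that $d=a+j-i$, so
that as $i$ varies, $d$ takes each value from $v-u$ to $v-2$ once.

Finally, the entries of $\omega_k+\rho$ are $1,\dots,a$ and $a+2,\dots,g+1$,
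and $w_{S_j}$ changes the signs of $a+2,\dots,a+j+1$. So the set of entries of
$w_{S_j}(\omega_k+\rho)$ is $T(u,v)$. Weyl's dimension formula for $\GL_g$
finishes the proof.
\end{proof}

The following consequence of Kostant's representatives will be used to
construct algebraic equivalences.

\begin{lem}\label{le:killed}
For $p\geq1$, the space $\cH^{p,p-1}$ is spanned by the classes
$y_i\wedge\theta^{p-1}$, together with the classes $w$ such that
$\gamma\wedge w=0$ for some nonzero $\gamma\in\bR$.
\end{lem}

\begin{proof}
In \eqref{eq:lie}, the terms of positive degree in $\Gamma'$ are spanned by
classes of the second kind. If $S\neq\emptyset$, then the last entry of
$\rho_S$ is negative, so $(g,g)\in\Phi_S$ and $Q_{gg}\wedge\eta_S=0$. The
translates $h\eta_S$ with $h\in\GL_g(\bQ)$ span $F_{\omega_k,S}$, and $h\eta_S$
is killed by the nonzero element $hQ_{gg}$ of $\Gamma\subset\bR$. There remain
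the spaces
$\theta^i\wedge F_{\omega_k,\emptyset}=\theta^i\wedge\ext^k\Lambda_\bQ^*$,
which have bidegree $(p,p-1)$ only for $k=1$ and $i=p-1$.
\end{proof}

\section{Algebraic triviality}
\label{ss:triviality}

In this section, we compare algebraically trivial cycles with decomposable
classes, and then prove the results of the Introduction. Until Theorem
\ref{th:griffiths}, $X$ is an arbitrary tropical torus.

Let $t$ be the first coordinate on $\bR\times X$. We have
$K^p_{\bR\times X}=K^p_X\oplus(t\wedge K^{p-1}_X)$ as $\Lambda$-modules. For
$r\in\bR$, denote by $\mathrm{ev}_r\colon K^p_{\bR\times X}\to K^p_X$ the
restriction to $\{t=r\}$, which replaces $t$ by the constant $r$.

Suppose that an oriented $(d+1)$-dimensional cell $\sigma$, on which $t$ is not
constant, has a facet $\tau$ in $\{t=r\}$. With the boundary orientation on
$\tau$, we have $e_\sigma=\nu\wedge e_\tau$ for an outward vector $\nu$.
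Restricting the form $\det(\nu\wedge e_\tau\wedge\cdot)$ to $\{t=r\}$, we find
\begin{equation}\label{eq:restrict}
\mathrm{ev}_r(\ell_\sigma)=t(\nu)\,\ell_\tau=\pm[\bZ:t(N_\sigma)]\,\ell_\tau.
\end{equation}
Here $\ell_\tau$ is taken in $X$, and the sign is positive if and only if
$t\leq r$ on $\sigma$.

\begin{proposition}\label{pr:necessary}
If $Z\in Z_d(X)$ is algebraically trivial, then $\cl(Z)\in\cD^p$.
\end{proposition}

\begin{proof}
Let $W$ be a tropical $(d+1)$-cycle on $B\times X$. As $B$ is connected, it
suffices to treat $Z=W_b-W_a$, where $[a,b]$ is a segment in an edge of $B$,
possibly ending at vertices. Let $c$ be the closure of the part of $W$ over
$(a,b)$, regarded as an adapted chain on $\bR\times X$. Then
$\partial c=c_b-c_a$, where $c_r$ is a closed chain supported in $\{t=r\}$. By
\eqref{eq:fiber} and \eqref{eq:restrict}, we have $\mathrm{ev}_r(c_r)=W_r$ for
$r=a,b$.

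Write $c_r=c'_r+t\wedge c''_r$, with coefficients in $K^p_X$ and $K^{p-1}_X$
respectively. Decomposing $c$ in the same way and projecting to $X$, we see
that $[c'_a]=[c'_b]$ in $\cH^{p,p}$ and $[c''_a]=[c''_b]$ in $\cH^{p,p-1}$.
Therefore $\cl(W_b)-\cl(W_a)=(b-a)\wedge[c''_a]$.
\end{proof}

For the converse, we construct two kinds of families over a circle.

\begin{lem}\label{le:kernel}
If $\cl(Z)=0$, then $Z$ is algebraically trivial.
\end{lem}

\begin{proof}
Write $Z=\partial b$ with $b\in C_{d+1}(X,K^p)$. On $\bR\times X$, the chain
$[0,1]\times Z+\{0\}\times b$ has the adapted boundary $\{1\}\times Z$. By
Proposition \ref{pr:moving}, there is an adapted chain $c$ with the same
boundary. Choose $R>1$ such that $c$ is supported in $\{|t|<R\}$. Then
$c+[1,R]\times Z$ is balanced away from $\{t=R\}$, and near $\{t=R\}$ it is a
half-cylinder over $Z$. Adding its mirror image under $t\mapsto2R-t$, with the
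same weights, we obtain a tropical cycle $W$ supported in $\{-R<t<3R\}$. Regard
it as a cycle on $(\bR/5R\bZ)\times X$. Then $W_R=Z$ and $W_{-R}=0$.
\end{proof}

\begin{lem}\label{le:circle}
Let $w\in\cH^{p,p-1}$ satisfy $\gamma\wedge w=0$ for some nonzero
$\gamma\in\bR$. Then for every $r\in\bR$, the class $r\wedge w$ lies in
$\cl(Z_d(X)_\alg)$.
\end{lem}

\begin{proof}
We may assume $\gamma>0$. Represent $w$ by a closed chain
$c\in C_d(X,K^{p-1})$, and write $\gamma\wedge c=\partial b$. Put
$Y=(\bR/\gamma\bZ)\times X$. In $C_\bullet(Y,K^p_Y)$, we have
$\{\gamma\}\times(t\wedge c)=\{0\}\times((t+\gamma)\wedge c)$. It follows that
\[z=[0,\gamma]\times(t\wedge c)-\{0\}\times b\]
is closed. By Proposition \ref{pr:moving}, we have $z=W+\partial z'$ for a
tropical cycle $W$ on $Y$ and a chain $z'$.

Let $r\in(0,\gamma)$ be such that $\{t=r\}$ contains no vertex of a cell
occurring in $z$, $W$ or $z'$; this excludes finitely many values. Intersect
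these chains with $\{t=r\}$ and apply $\mathrm{ev}_r$. This operation commutes
with $\partial$ up to sign. It sends $z$ to $r\wedge c$, and it sends $W$ to
$W_r$ by \eqref{eq:fiber} and \eqref{eq:restrict}. Hence
$\cl(W_r-W_{r'})=(r-r')\wedge w$ for any two such values $r,r'$. The
differences $r-r'$ generate $\bR$.
\end{proof}

\begin{theorem}\label{th:griffiths}
Let $X$ be a very general principally polarized tropical abelian variety. Then
$\cl$ induces an isomorphism $\Griff_d(X)\simeq\cH^{p,p}_+/\cD^p$.
\end{theorem}

\begin{proof}
By Lemma \ref{le:koszul} (1) and Propositions \ref{pr:moving} and
\ref{pr:necessary}, the map is well defined and surjective. By Lemma
\ref{le:kernel}, it is injective provided that
$\cD^p\subset\cl(Z_d(X)_\alg)$. We may assume $p\geq1$. In view of Lemmas
\ref{le:killed} and \ref{le:circle}, only the classes
$r\wedge y_i\wedge\theta^{p-1}$ remain to be considered.

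By Proposition \ref{pr:moving}, there is a cycle $Z$ with $\cl(Z)=\theta^p$.
Let $x$ be $r$ times the $i$-th standard basis vector. Then
$D_x=r\wedge\iota_i$ has square zero, and Lemma \ref{le:koszul} (2) gives
\[\cl(Z-T_xZ)=D_x\theta^p=p\cdot r\wedge y_i\wedge\theta^{p-1}.\]
The cycle $Z-T_xZ$ is algebraically trivial by Lemma \ref{le:translate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:1}]
The decomposition and Property (i) follow from Theorem \ref{th:griffiths} and
Proposition \ref{pr:indecomposable}. Property (ii) follows from Lemma
\ref{le:koszul} (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:1}]
Every admissible pair contributes to at least one $d$, since $v-u\leq v-2$. So
for (1) we must decide when $n=g+2\geq3$ has no admissible pair, which is a
classical exercise. The solutions of $n=u+\cdots+v$ with $1\leq u\leq v$
correspond to the factorizations $2n=(v-u+1)(u+v)$ into two factors of opposite
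parity, and hence to the odd divisors of $n$. One solution has $u=v$. Another
has $u=1$ if and only if $n$ is triangular. All others are admissible. So there
is no admissible pair if and only if $n$ is a power of $2$, or $n$ is
triangular and equal to $2^e\ell$ with $\ell$ an odd prime. In the latter case,
$2^{e+1}\ell$ is a product of two consecutive integers, which means that
$\ell=2^{e+1}\pm1$.

For (2), a pair contributes to $d=1$ if and only if $v=u+1$, that is,
$g=2u-1$ with $u\geq2$. For (3), we have $2v-1\leq g+2$, so every contributing
$d$ satisfies $d\leq v-2\leq(g-1)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:2}]
By Lemma \ref{le:koszul} (1) and Propositions \ref{pr:moving} and
\ref{pr:necessary}, it suffices to show that $\cH^{p,p}_+\neq\cD^p$ for the
torus $X\times X$ and $p=2g-1$. For this torus, \eqref{eq:lie} holds with
$\ext H\otimes\ext H$ in place of $\ext H$.

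Put $s=\lfloor g/2\rfloor\geq1$. Take $\mu=\omega_{s+2}$ if $g$ is odd, and
$\mu=\omega_{s+1}+\omega_1$ if $g$ is even. In both cases, the entries of $\mu$
add up to $s+2$, and the last nonzero one is $\mu_{g+1-s}=1$. The module
$U_\mu$ occurs in $\ext H\otimes\ext H$ in total degree $s+2$. By duality it
also occurs in total degree $4g-s-2$, and we fix a copy there.

On $F_{\mu,S}$, the $y$-degree minus the $m$-degree is the sum of the entries
of $w_S\mu$, which is $s+2-2\sum_{b\in S}\mu_{g+1-b}$. For $S=\{s\}$ this
equals $s$. So $F_{\mu,\{s\}}$ has $y$-degree $p$, $m$-degree $p-s$ and real
degree $s$, and lies in $\cH^{p,p}_+$. Any $S$ giving the same $y$-degree and
$m$-degree contains an element $b\geq s$, and so has $\|S\|\geq s$. Hence
$F_{\mu,\{s\}}$ meets $\Gamma\wedge H^\bullet(\fn,U_\mu)$ trivially. Since
$H^\bullet(\fn,U_\mu)$ is a direct summand of the $\ext\Gamma$-module
$H^\bullet(\fn,\ext H\otimes\ext H)$, the nonzero space $F_{\mu,\{s\}}$ injects
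into $\cH^{p,p}_+/\cD^p$.
\end{proof}

\begin{thebibliography}{ACM25}

\bibitem[ACM25]{ACM25} O.~Amini, D.~Corey, and L.~Monin, \emph{Tropical
Abel--Jacobi theory}, arXiv:2504.14415.

\bibitem[Blo74]{Blo74} S.~Bloch, \emph{$K_2$ and algebraic cycles}, Ann. of
Math. (2) \textbf{99} (1974), 349--379.

\bibitem[Bro82]{Bro82} K.~S.~Brown, \emph{Cohomology of groups}, Graduate Texts
in Mathematics, vol.~87, Springer, 1982.

\bibitem[Cer83]{Cer83} G.~Ceresa, \emph{$C$ is not algebraically equivalent to
$C^-$ in its Jacobian}, Ann. of Math. (2) \textbf{117} (1983), 285--291.

\bibitem[Cor26]{Cor26} A.~Corradini, \emph{Algebraically trivial tropical
cycles are smash-nilpotent}, arXiv:2608.21988.

\bibitem[Dup01]{Dup01} J.~L.~Dupont, \emph{Scissors congruences, group homology
and characteristic classes}, World Scientific, 2001.

\bibitem[Fak96]{Fak96} N.~Fakhruddin, \emph{Algebraic cycles on generic abelian
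varieties}, Compositio Math. \textbf{100} (1996), 101--119.

\bibitem[GS23]{GS23} A.~Gross and F.~Shokrieh, \emph{Tautological cycles on
tropical Jacobians}, Algebra Number Theory \textbf{17} (2023);
arXiv:1910.07165.

\bibitem[Kos61]{Kos61} B.~Kostant, \emph{Lie algebra cohomology and the
generalized Borel--Weil theorem}, Ann. of Math. (2) \textbf{74} (1961),
329--387.

\bibitem[Liu17]{Liu17} Y.~Liu, \emph{Weight decomposition of de Rham cohomology
sheaves and tropical cycle classes for non-Archimedean spaces}, arXiv preprint,
2017.

\bibitem[MZ08]{MZ08} G.~Mikhalkin and I.~Zharkov, \emph{Tropical curves, their
Jacobians and theta functions}, Curves and abelian varieties, Contemp. Math.,
vol.~465, Amer. Math. Soc., 2008, 203--230.

\bibitem[MZ14]{MZ14} G.~Mikhalkin and I.~Zharkov, \emph{Tropical eigenwave and
intermediate Jacobians}, Homological mirror symmetry and tropical geometry,
Springer, 2014, 309--349.

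\bibitem[Mor93]{Mor93} R.~Morelli, \emph{Translation scissors congruence}, Adv.
Math. \textbf{100} (1993), 1--27.

\bibitem[NS89]{NS89} Yu.~P.~Nesterenko and A.~A.~Suslin, \emph{Homology of the
general linear group over a local ring, and Milnor's $K$-theory}, Izv. Akad.
Nauk SSSR Ser. Mat. \textbf{53} (1989), 121--146.

\bibitem[Nor89]{Nor89} M.~V.~Nori, \emph{Cycles on the generic abelian
threefold}, Proc. Indian Acad. Sci. Math. Sci. \textbf{99} (1989), 191--196.

\bibitem[Voi14]{Voi14} C.~Voisin, \emph{Infinitesimal invariants for cycles
modulo algebraic equivalence and $1$-cycles on Jacobians}, Algebr. Geom.
\textbf{1} (2014), 140--165.

\bibitem[Zha15]{Zha15} I.~Zharkov, \emph{$C$ is not equivalent to $C^-$ in its
Jacobian: a tropical point of view}, Int. Math. Res. Not. IMRN (2015), no.~3,
817--829.

\bibitem[Zuc81]{Zuc81} S.~Zucker, \emph{Locally homogeneous variations of Hodge
structure}, Enseign. Math. (2) \textbf{27} (1981), 243--276.

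\end{thebibliography}

\end{document}
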